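\documentclass{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}

\newcommand\KK{{\mathbb K}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\Ccal{{\mathcal C}}
\newcommand\Fcal{{\mathcal F}}
\newcommand\Ical{{\mathcal I}}
\newcommand\Jcal{{\mathcal J}}
\newcommand\Lcal{{\mathcal L}}
\newcommand\Ncal{{\mathcal N}}
\newcommand\Ocal{{\mathcal O}}
\newcommand\Pcal{{\mathcal P}}
\newcommand\Qcal{{\mathcal Q}}
\newcommand\Scal{{\mathcal S}}
\newcommand\Vcal{{\mathcal V}}
\newcommand\Zcal{{\mathcal Z}}
\newcommand\Hfr{{\mathfrak H}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\rk}{rk}
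\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title[Base Rings of Representable Matroids are Koszul]{Base Rings of Matroids Representable in Characteristic Zero are Koszul}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 05B35; Secondary: 13F65, 14M25, 16S37}

\begin{abstract}
Herzog and Hibi asked whether the base ring of every matroid or discrete polymatroid is Koszul. This strengthens White's conjecture that the toric ideal of a matroid is generated by quadrics. We give a positive answer in characteristic zero for all matroids and polymatroids representable in that characteristic. In particular, every torus orbit closure in a complex Grassmannian or flag variety of type A has a Koszul coordinate ring. The proof rests on a new vanishing theorem for tensor powers of the tautological bundles on the permutohedral variety.
\end{abstract}

\maketitle

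\section{Introduction}

The {\em base ring} $R_M$ of a matroid $M$ on $E$ is the subalgebra of $\KK[x_e:e\in E]$ generated by the monomials $\prod_{e\in B}x_e$, where $B$ runs over the bases and each generator has degree one. Its ideal of relations is the {\em toric ideal} $I_M$. When $M$ is represented by a point of a Grassmannian, $R_M$ is the homogeneous coordinate ring of the closure of the torus orbit of that point. White \cite{White1980} proposed several descriptions of the generators of $I_M$, of which the weakest is the following.

\begin{conjecture} \label{conj:White}
    The ideal $I_M$ is generated by quadrics.
\end{conjecture}

A standard graded algebra $R$ is {\em Koszul} if $\Tor_i^R(\KK,\KK)$ is concentrated in degree $i$ for every $i$. The condition for $i=2$ says that the relations of $R$ are quadratic. Thus the next question, due to Herzog and Hibi \cite{HH}, asks for Conjecture~\ref{conj:White} together with its analogues for all higher syzygies of $\KK$.

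\begin{question} \label{q:HH}
    Is the base ring of every matroid, or more generally of every discrete polymatroid, Koszul?
\end{question}

Two other strengthenings of Conjecture~\ref{conj:White} were disproved in 2026. Larson \cite{Larson} found a binary matroid for which the symmetric exchange binomials do not generate $I_M$, and the toric ideal of the Fano matroid has no quadratic Gr\"obner basis \cite{BCLLM,DFMR}. Among the variants compared in \cite[Figure~1]{Larson}, this leaves exactly Conjecture~\ref{conj:White} and Question~\ref{q:HH}. We refer to that paper for the history and single out two results.

\begin{theorem} \cite{Conca} \label{thm:Conca}
    The base ring of a transversal polymatroid is Koszul.
\end{theorem}

\begin{theorem} \cite{Ercan} \label{thm:Ercan}
    The symmetric exchange binomials generate $I_M$ if $M$ is regular, is split, or has rank or corank at most five.
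\end{theorem}

The graphic case of Theorem~\ref{thm:Ercan} is due to Blasiak \cite{Blasiak} and the paving case to Yu and Yuen \cite{YY}. The split case was also proven by Bai and Zhang \cite{BZ}. Much less is known about Question~\ref{q:HH}. Apart from Theorem~\ref{thm:Conca}, the positive answers we know of come from quadratic Gr\"obner bases, as for uniform and lattice path matroids \cite{Sturmfels,Schweig}, and we are not aware of an answer even for graphic matroids. Our main result is the following.

\begin{theorem} \label{thm:A}
    Let $M$ be a matroid representable over some field of characteristic zero. Then $R_M$ is Koszul over every field of characteristic zero.
\end{theorem}

This covers all graphic and regular matroids, gammoids, and positroids. The theorem also passes to {\em representable polymatroids}, whose rank functions are $T\mapsto\dim\sum_{i\in T}V_i$ for subspaces $V_i$ of a vector space. Transversal polymatroids are the case of coordinate subspaces.

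\begin{corollary} \label{cor:poly}
    In characteristic zero, the base ring of every representable polymatroid is Koszul. So is the homogeneous coordinate ring of every torus orbit closure in a partial flag variety of type A, embedded by any very ample line bundle of the flag variety.
\end{corollary}

Theorem~\ref{thm:A} contains Conjecture~\ref{conj:White} for the same matroids, which is the characteristic zero case of \cite[Conjecture~10.10]{Michalek}. Consequently, for such a matroid, White's conjecture on symmetric exchanges holds for tuples of all lengths as soon as it holds for pairs. Our argument does not treat non-representable matroids or small characteristics.

\subsection{Overview of the Strategy}

A representation of $M$ gives tautological bundles $\Scal$ and $\Qcal$ on the permutohedral variety $X$ \cite{BEST}, and $R_M$ is the section ring of $\Lcal=\det\Qcal$. Vanishing theorems for the positive bundles built from $\Scal^\vee$ or $\Qcal$ are proven in \cite{BF,Eur}; see also \cite{EFL}. An approach to Conjecture~\ref{conj:White} through the cohomology of tautological bundles was proposed by Liu \cite{Liu}. What we need is a bound for the negative bundles, which improves by one with each twist by $\Lcal$.

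\begin{theorem} \label{thm:B}
    In characteristic zero, let $\Fcal$ be $\Scal$ or $\Qcal^\vee$, and let $t,k\geq 0$. Then
    $$H^p(X,\Fcal^{\otimes t}\otimes\Lcal^k)=0\quad\text{for all } p>\max(t-k,0).$$
\end{theorem}

The proof of Theorem~\ref{thm:A} goes as follows, where {\em degree} refers to the exponent $t$.

\begin{enumerate}
    \item Each weight space in Theorem~\ref{thm:B} is computed by a complex indexed by chains of flats of an auxiliary polymatroid. The complex has a filtration whose pieces come from minors.
    \item In degree at most $k$, we prove acyclicity by extending linear functionals along $k$ disjoint spanning sets, one for each tensor factor.
    \item In degrees $k+1$ and $k+2$, there are too few spanning sets. Instead, a double counting argument shows that the linear dependencies supported on flats of rank at most $k$ satisfy no unexpected relations, even with twisted coefficients.
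    \item All higher degrees follow from the filtration.
    \item Tensor powers of $\Scal^\vee$ are resolved by those of $\Qcal^\vee$, and tensor powers of $\Qcal$ by those of $\Scal$. Theorem~\ref{thm:B} lets us alternate between the two resolutions and prove that all the resulting $R_M$-modules have linear resolutions. This induction is in the spirit of Koszul filtrations \cite{CTV}.
\end{enumerate}

\section{Background}

For matroid terminology we follow \cite{Oxley}. The Betti numbers of a semigroup algebra depend on the field only through its characteristic, so we fix an algebraically closed field $\KK$ of characteristic zero. Let $M$ be represented by vectors $(v_e)_{e\in E}$ spanning a $\KK$-vector space $V$. Put $n=|E|$ and $r=\dim V$, and let $\rk$ be the rank function. Let $Z$ be the kernel of $\KK^E\to V$, $e\mapsto v_e$. For $G\subset E$ and $u\in\ZZ^E$, write $Z_G=Z\cap\KK^G$ and $u(G)=\sum_{e\in G}u_e$. The {\em Gale dual} configuration consists of the coordinate functionals $w_e\in Z^*$.

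The permutohedral variety $X$ is a smooth projective toric variety with torus $(\KK^\times)^E/\KK^\times$. Its rays are indexed by the non-empty proper subsets of $E$ and its cones by chains of such subsets. As $x$ varies in the torus, the kernels and images of the maps $e\mapsto x_ev_e$ extend to an exact sequence of equivariant vector bundles \cite{BEST}
$$0\to\Zcal\to\Ocal^E\to\Vcal\to 0.$$
Here $\Scal=\Vcal^\vee$, $\Qcal=\Zcal^\vee$, and $\Lcal=\det\Vcal\cong\det\Qcal$. The automorphism $x\mapsto x^{-1}$ of $X$ carries $(\Scal,\Qcal)$ to the pair $(\Zcal,\Vcal)$ of the Gale dual. So results about $\Zcal$ and $\Vcal$ yield results about $\Scal$ and $\Qcal$, which we refer to as {\em duality}.

The nef equivariant line bundles $\Ncal_f$ on $X$ correspond to submodular functions $f:2^E\to\ZZ$ with $f(\emptyset)=0$. The space $H^0(\Ncal_f)$ has a basis indexed by the weights $u\in\ZZ^E$ with $u(E)=f(E)$ and $u(G)\leq f(G)$ for all $G$. By Edmonds' theorem on sums of polymatroids \cite{Edmonds}, the map $H^0(\Ncal_f)\otimes H^0(\Ncal_{f'})\to H^0(\Ncal_{f+f'})$ is onto. We have $\Lcal=\Ncal_{\rk}$, hence $R_M=\bigoplus_{k\geq0}H^0(\Lcal^k)$.

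We use Klyachko's formula for the cohomology of equivariant bundles in the following special case. The space $A^G$ below consists of the rational sections of weight $u$ that are regular along the divisor indexed by $G$.

\begin{theorem} \cite[Section~4]{Klyachko} \label{thm:Klyachko}
    The weights $u$ of $H^p(\Zcal^{\otimes t}\otimes\Ncal_f)$ satisfy $u(E)=t+f(E)$. For such $u$, put $g=u-f$ and $A=Z^{\otimes t}$. Let $A^G\subset A$ be spanned by the pure tensors with at least $g(G)$ factors in $Z_G$. Then the weight space is the $p$-th cohomology of the complex
    $$C^0=A,\qquad C^p=\bigoplus_{\emptyset\subsetneq G_1\subsetneq\cdots\subsetneq G_p\subsetneq E}A/(A^{G_1}+\cdots+A^{G_p}),$$
    with the simplicial coboundary map.
\end{theorem}

The function $g$ is supermodular. So each $G$ has a smallest subset $\pi(G)$ on which $g$ attains its maximum over the subsets of $G$. Call $G$ {\em cyclic} if $\pi(G)=G$, that is, if $g(G')<g(G)$ for all $G'\subsetneq G$. Let $Y=\pi(E)$, so that $g(Y)\geq t$.

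\begin{proposition} \label{prop:retract}
    If $g(Y)>t$, then $C^\bullet$ is exact. If $g(Y)=t$, then its cohomology is unchanged when we replace $Z$ by $Z_Y$ and use only the cyclic sets strictly between $\emptyset$ and $Y$. In particular, $H^p(\Zcal^{\otimes t}\otimes\Ncal_f)=0$ for $p\geq\max(t,1)$.
\end{proposition}

\begin{proof}
    Since $A^\emptyset=A^E=A$, we may allow $\emptyset$ and $E$ in chains. For $G\subset G'$, supermodularity gives $g(\pi G\cap\pi G')\geq g(\pi G)$, so $\pi$ preserves inclusions. Moreover $\pi G\subset G$ and $A^{\pi G}\subset A^G$. Therefore the prism operator
    $$(h\omega)(G_1,\ldots,G_p)=\sum_{i=1}^p(-1)^i\omega(\pi G_1,\ldots,\pi G_i,G_i,\ldots,G_p)$$
    is well defined, where cochains vanish on sequences with a repetition. As usual, it shows that restriction to chains of cyclic sets is a homotopy equivalence.

    The largest cyclic set is $Y$. Using a basis of $Z$ adapted to each chain, we see that $0\to A^Y\to A\to A/A^Y\to0$ induces a short exact sequence of complexes. The complex of $A/A^Y$ is exact, because adding $Y$ to a chain does not change its coefficient space. The space $A^Y$ is zero if $g(Y)>t$, and is $Z_Y^{\otimes t}$ if $g(Y)=t$. In the latter case, chains containing $\emptyset$ or $Y$ contribute nothing. The remaining chains have at most $\max(t-1,0)$ members, as $g$ increases strictly along them.
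\end{proof}

The next statement is close to results in \cite{BF,Eur,EFL}.

\begin{corollary} \label{cor:pure}
    Let $\Fcal$ be $\Vcal$ or $\Qcal$, viewed as a quotient of $\Ocal^E$, and let $\Ncal$ be nef. Then $\Fcal^{\otimes m}\otimes\Ncal$ has no higher cohomology, and $(\KK^E)^{\otimes m}\otimes H^0(\Ncal)\to H^0(\Fcal^{\otimes m}\otimes\Ncal)$ is onto.
\end{corollary}

\begin{proof}
    By duality, take $\Fcal=\Vcal$. The complex $(\Zcal\to\Ocal^E)^{\otimes m}$ resolves $\Vcal^{\otimes m}$, and its $j$-th term is a sum of copies of $\Zcal^{\otimes j}$. Now apply Proposition~\ref{prop:retract}.
\end{proof}

\subsection{Convention of Notation} \label{sec:notation}

From here to the end of Section~\ref{sec:vanishing}, an integer $k\geq2$ is fixed. Given vectors $(w_e)_{e\in Y}$ spanning a space $W$, let $W_T$ be the span of the $w_e$ with $e\in T$. Let $D$ be the kernel of $\KK^Y\to W$ and put $D_T=D\cap\KK^T$. We keep the letters $v_e,V,Z,\rk$ for the Gale dual configuration. Thus $Z=W^*$, the annihilator of $W_T$ is $Z_{Y\setminus T}$, and $\dim D_T=\rk(Y)-\rk(Y\setminus T)$.

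\begin{definition}
    A {\em weighted configuration} $\Ccal$ consists of such vectors and a vector $u\in\ZZ^Y$ for which
    $$d(T):=u(T)-k\dim D_T$$
    is positive whenever $T\neq\emptyset$. A {\em flat} is a set $F\subset Y$ with $d(F)<d(T)$ for all $T\supsetneq F$. Its {\em rank} is $d(F)$, and it is {\em non-trivial} if $F\neq\emptyset,Y$. The {\em rank} of $\Ccal$ is $\rho=d(Y)$.
\end{definition}

Flats are always meant in this sense. Since $d$ is submodular, it has a largest minimizer $\cl(T)$ among the supersets of $T$, and this is the smallest flat containing $T$. Hence $d(\cl T)\leq d(T)$, and intersections of flats are flats.

A flat $F$ gives two weighted configurations. The restriction $\Ccal|F$ consists of the vectors $(w_e)_{e\in F}$ in $W_F$, and the contraction $\Ccal/F$ consists of the images of the other vectors in $W/W_F$. Their flats correspond to the flats of $\Ccal$ below and above $F$ respectively, with ranks lowered by $d(F)$ in the second case. The Gale dual of $\Ccal/F$ is $(v_e)_{e\in Y\setminus F}$.

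A {\em filtered space} is a vector space $U$ with subspaces $U_F$ increasing with the flat $F$, such that $U_\emptyset=0$ and $U_Y=U$. Examples are $W$, $D$ and $\KK^Y$. For a non-empty flat $F_0$, let $P(F_0)$ be the one-dimensional filtered space with $P(F_0)_F\neq0$ exactly when $F\supset F_0$. Note that $\KK^Y=\bigoplus_eP(\cl(e))$. A functional on $U$ is {\em alive on $F$} if it does not vanish on $U_F$.

Suppose we are given filtered spaces $U^1,\ldots,U^t$, and for each non-trivial flat $F$ a family $\Sigma_F$ of subsets of $[t]$ that is closed under taking subsets and possibly empty. Put
$$A_F=\sum_{J\in\Sigma_F}\ \bigotimes_{i\in J}U^i\otimes\bigotimes_{i\notin J}U^i_F,$$
with the factors in their original order. We obtain a chain complex with
$$C_0=U^1\otimes\cdots\otimes U^t,\qquad C_p=\bigoplus_{F_1\subsetneq\cdots\subsetneq F_p}A_{F_1}\cap\cdots\cap A_{F_p},$$
where the sum is over chains of non-trivial flats and the boundary map is simplicial.

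\begin{definition}
    For $t\geq1$, let $K_t(\Ccal;U)$ be the complex given by $U^1=\cdots=U^{t-1}=W$, $U^t=U$, and $\Sigma_F=\{J:|J|\leq t-1-d(F)\}$. Put $K_t(\Ccal)=K_t(\Ccal;W)$, and let $K_0(\Ccal)$ be $\KK$ in degree zero.
\end{definition}

The dual of $H_0(K_t(\Ccal;U))$ consists of the tensors that, for each non-trivial flat $F$, can be written as a sum of pure tensors with at most $d(F)$ factors alive on $F$.

Take $f=k\rk$ and $g(Y)=t$ in Proposition~\ref{prop:retract}. The Gale dual of $(v_e)_{e\in Y}$ with the weights $u$ is then a weighted configuration of rank $t$, with $d(T)=t-g(Y\setminus T)$. Its flats are the complements of the cyclic sets. Dualizing the complex there gives the following.

\begin{proposition} \label{prop:dictionary}
    Every non-zero weight space of $H^p(\Zcal^{\otimes t}\otimes\Lcal^k)$ is dual to $H_p(K_t(\Ccal))$ for some weighted configuration $\Ccal$ of rank $t$.
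\end{proposition}

Although only $t=\rho$ occurs here, the induction requires all $t\leq\rho+1$.

\subsection{Two Lemmas on Filtrations}

We write $[1]$ for the shift raising homological degrees by one.

\begin{lemma} \label{lem:step}
    Let $C$ be the complex of $(U^i)$ and $(\Sigma_F)$. Fix a non-trivial flat $F$ and a maximal $J\in\Sigma_F$, and let $C'\subset C$ be obtained by deleting $J$ from $\Sigma_F$. Then $C/C'\cong(C^-\otimes C^+)[1]$, where
    \begin{enumerate}
        \item $C^-$ is the complex on $\Ccal|F$ of the spaces $(U^i_F)_{i\notin J}$ and the families $\{J'\subset[t]\setminus J: J\cup J'\in\Sigma_{F'}\}$, for $F'\subsetneq F$;
        \item $C^+$ is the complex on $\Ccal/F$ of the spaces $(U^i/U^i_F)_{i\in J}$ and the families $\{J'\subset J:J'\in\Sigma_{F'}\}$, for $F'\supsetneq F$.
    \end{enumerate}
\end{lemma}

\begin{proof}
    Only chains through $F$ contribute to $C/C'$. For such a chain, choose adapted bases of all $U^i$. Its coefficient space in $C$ is spanned by the basis tensors for which, at each member $F'$, the set of positions lying outside $U^i_{F'}$ belongs to $\Sigma_{F'}$. The tensors surviving in $C/C'$ are those for which this set is $J$ at $F$. They span the asserted subspace of $\bigotimes_{i\notin J}U^i_F\otimes\bigotimes_{i\in J}U^i/U^i_F$. The face that omits $F$ lands in $C'$, and the other faces give the differential of $C^-\otimes C^+$.
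\end{proof}

\begin{lemma} \label{lem:filtration}
    For $t\geq1$, the complex $K_t(\Ccal;U)$ is obtained from its subcomplex $K_{t-1}(\Ccal)\otimes U$ by a sequence of steps as in Lemma~\ref{lem:step}. There is one step for each non-trivial flat $F$ of rank $q\leq t-1$ and each $J\subset[t-1]$ of size $b=t-1-q$, and its quotient is
    \begin{equation} \label{eq:piece}
        \big(K_{q+1}(\Ccal|F;U_F)\otimes K_b(\Ccal/F)\big)[1].
    \end{equation}
\end{lemma}

\begin{proof}
    The subcomplex is given by $\Sigma'_F=\{J:|J\setminus\{t\}|\leq t-2-d(F)\}$, and $\Sigma_F\setminus\Sigma'_F$ consists of the subsets of $[t-1]$ of size $b$. Add these sets, treating the flats in order of increasing rank. When $F$ is treated, the flats below it carry $\Sigma$ and those above it carry $\Sigma'$. Lemma~\ref{lem:step} then gives (\ref{eq:piece}).
\end{proof}

\section{Degree at Most $k$}

A {\em packing} of $\Ccal$ is a tuple $(S_1,\ldots,S_k)$ of subsets of $Y$ such that each $(v_e)_{e\in S_i}$ spans $V$ and each $e$ lies in at most $u_e$ of the sets.

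\begin{lemma} \label{lem:span}
    Let $0\leq b\leq\min(k,\rho)$. Then $H_0(K_b(\Ccal))^*$ is spanned by tensors of the form $z_1\otimes\cdots\otimes z_b$, where $z_i\in Z_{S_i}$ for some packing $(S_1,\ldots,S_k)$. For $b=0$, this means that a packing exists.
\end{lemma}

\begin{proof}
    We work with the bundles of $(v_e)_{e\in Y}$, so $n=|Y|$ and $r=\rk(Y)$. Let $h$ be the function equal to $1$ on all non-empty sets, and put $\Ncal=\Lcal^{k-b}\otimes\Ncal_h^{\rho-b}$. By Theorem~\ref{thm:Klyachko}, the weight $u$ part of $H^0((\Zcal\otimes\Lcal)^{\otimes b}\otimes\Ncal)$ consists of the tensors that, for each non-empty $T\subsetneq Y$, are sums of pure tensors with at most $d(T)$ factors non-zero on $W_T$. The condition at $T$ follows from the one at $\cl(T)$, and is vacuous if $\cl(T)=Y$. So this weight space is $H_0(K_b(\Ccal))^*$.

    Up to a character, $\Zcal\otimes\Lcal\cong\bigwedge^{n-r-1}\Qcal$, which is a direct summand of a tensor power of $\Qcal$. Under this isomorphism, the surjection from the trivial bundle becomes the map $\bigwedge^{r+1}\Ocal^Y\to\Zcal\otimes\Lcal$ of Cramer's rule. It sends an $(r+1)$-set $S$ to a section of weight $1_S$ given by a vector of $Z_S$, and this vector is zero unless $S$ spans $V$. By Corollary~\ref{cor:pure}, our space is spanned by products of $b$ such sections with a section of $\Ncal$. The weight of the latter is a sum of $k-b$ bases and a non-negative vector. As the total weight is $u$, the $b$ sets and the $k-b$ bases form a packing.
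\end{proof}

\begin{lemma} \label{lem:lift}
    Let $F$ be a non-trivial flat and let $(S_1,\ldots,S_k)$ be a packing of $\Ccal/F$.
    \begin{enumerate}
        \item For each $i$, the restriction map $Z\to W_F^*$ has a linear section $\sigma_i$ with image in $Z_{F\cup S_i}$.
        \item Call $i$ {\em exceptional} for a flat $F'$ if some element of $Z_{F\cup S_i}$ is alive on $F'$ but not on $F\cap F'$. At most $d(F')-d(F\cap F')$ indices are exceptional for $F'$.
    \end{enumerate}
\end{lemma}

\begin{proof}
    Since $S_i$ spans every $v_e$ with $e\notin F$, we can rewrite the part of any $z\in Z$ outside $F$ in terms of $S_i$. This proves (1).

    For (2), put $T=F'\setminus F$ and $\delta=\dim D_{F'}-\dim D_{F\cap F'}$. Then $\delta$ is the rank of $(v_e)_{e\in T}$ modulo the span of $(v_e)_{e\notin F'}$. Modulo this span, $S_i\cap T$ spans $T$, so $|S_i\cap T|\geq\delta$. If equality holds, then $S_i\cap T$ is independent in the quotient. In that case an element of $Z_{F\cup S_i}$ whose support avoids $F\cap F'$ also avoids $T$, so $i$ is not exceptional. Finally,
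    $$\sum_{i=1}^k(|S_i\cap T|-\delta)\leq u(T)-k\delta=d(F')-d(F\cap F').\qedhere$$
\end{proof}

\begin{proposition} \label{prop:low}
    Let $1\leq t\leq\rho+1$. The homology of $K_t(\Ccal;U)$ is concentrated in degree zero in each of the following cases:
    \begin{enumerate}
        \item $U=W$ and $t\leq k$;
        \item $U=P(F_0)$ for a non-empty flat $F_0$, and $t\leq k+1$.
    \end{enumerate}
\end{proposition}

\begin{proof}
    We prove both cases by induction on $|Y|+t$, using Lemma~\ref{lem:filtration}. The initial subcomplex has homology only in degree zero. Consider the step $C'\subset C$ indexed by $(F,J)$. In case (2) we may assume $F\supset F_0$, since the quotient is zero otherwise. By induction, (\ref{eq:piece}) has homology only in degree one, namely
    $$H_1(C/C')=H_0(K_{q+1}(\Ccal|F;U_F))\otimes H_0(K_b(\Ccal/F)).$$
    So it suffices to show that the connecting map $H_1(C/C')\to H_0(C')$ is injective.

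    By Lemma~\ref{lem:span}, the dual of $H_1(C/C')$ is spanned by tensors $\alpha\otimes\beta$. Here $\alpha$ is a functional on the first factor, and $\beta=z_1\otimes\cdots\otimes z_b$ comes from a packing $(S_1,\ldots,S_k)$ of $\Ccal/F$. In both cases at most $k$ of the $t$ positions carry the space $W$. Hence we can apply distinct maps among $\sigma_{b+1},\ldots,\sigma_k$ to the positions of $\alpha$ that carry $W_F^*$. Let $\gamma$ be the tensor with $\beta$ in the positions $J$ and this extension of $\alpha$ in the others. We check that $\gamma$ annihilates the space $A_{F'}$ of $C'$ for every non-trivial flat $F'$.

    {\bf Case I}: $F'\not\supset F$. Write $\alpha$ as a sum of pure tensors with at most $d(F\cap F')$ factors alive on $F\cap F'$. The $z_i$ are not alive on $F$. So in each resulting summand of $\gamma$, a factor alive on $F'$ is either one of these factors or has an exceptional index. This includes the last factor in case (2), because $F_0\subset F'$ implies $F_0\subset F\cap F'$. By Lemma~\ref{lem:lift}, at most $d(F')$ factors are alive on $F'$, as required.

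    {\bf Case II}: $F'\supsetneq F$. Here $C'$ uses the family $\Sigma'_{F'}$. By Lemma~\ref{lem:lift}, at least $b-(d(F')-q)=t-1-d(F')$ of the $z_i$ vanish on $W_{F'}$. They occupy positions in $[t-1]$, so no member of $\Sigma'_{F'}$ contains all of these positions.

    {\bf Case III}: $F'=F$. No set allowed at $F$ in $C'$ contains $J$, and every $z_i$ vanishes on $W_F$.

    Thus $\gamma$ is a functional on $H_0(C')$. Its composition with the connecting map is $\alpha\otimes\beta$, which proves injectivity.
\end{proof}

\section{Degrees $k+1$ and $k+2$}

We now resolve the last tensor factor. The sequence $0\to D\to\KK^Y\to W\to0$ splits compatibly with any single chain of flats, so it gives an exact sequence
\begin{equation} \label{eq:SES}
    0\to K_t(\Ccal;D)\to K_t(\Ccal;\KK^Y)\to K_t(\Ccal)\to0.
\end{equation}
To use it, we need to understand the filtered space $D$.

\subsection{Dependencies on Flats of Small Rank}

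Let $\Pcal$ be the set of non-trivial flats of rank at most $k$. An {\em ideal} is a down-closed subset of $\Pcal$, and $\langle F\rangle$ denotes the ideal of flats contained in $F$. For each $F\in\Pcal$, choose a complement $D_F^\circ$ of $\sum_{F'\subsetneq F}D_{F'}$ in $D_F$. For an ideal $\Jcal$, put
$$D_\Jcal=\sum_{F\in\Jcal}D_F,\qquad c(\Jcal)=\sum_{F\in\Jcal}\dim D_F^\circ,\qquad \varphi(\Jcal)=u\Big(\bigcup\Jcal\Big)-k\,c(\Jcal).$$
An element $e$ lies in $\bigcup\Jcal$ exactly when $\cl(e)\in\Jcal$. Hence $\varphi(\Jcal)$ is a sum over $F\in\Jcal$ of numbers depending only on $F$, much as with Mason's $\alpha$-function \cite{Mason}.

Let $\Jcal$ be a union of ideals $\Jcal^i$, and let $\Ical^i=\Jcal^i\cap\bigcup_{j\neq i}\Jcal^j$ be the part that $\Jcal^i$ shares with the others. Let $\Jcal_{(m)}$ be the ideal of flats lying in at least $m$ of the $\Jcal^i$. Counting the contribution of each flat gives
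\begin{equation} \label{eq:count}
    \sum_i\Big(\varphi(\Jcal^i)-\tfrac12\varphi(\Ical^i)\Big)=\varphi(\Jcal)+\tfrac12\sum_{m\geq3}\varphi(\Jcal_{(m)}).
\end{equation}

\begin{proposition} \label{prop:free}
    The sum of the spaces $D_F^\circ$ over $F\in\Pcal$ is direct. Consequently $\varphi(\langle F\rangle)=d(F)$ for $F\in\Pcal$, and $\varphi(\Jcal)\geq d(\bigcup\Jcal)>0$ for every non-empty ideal $\Jcal$.
\end{proposition}

\begin{proof}
    We show $\dim D_\Jcal=c(\Jcal)$ by induction on $|\Jcal|$. The stated consequences then hold for each ideal for which this is known. If $\Jcal=\langle F\rangle$, the claim follows from the choice of $D_F^\circ$. So let $F_1,\ldots,F_m$ be the maximal members of $\Jcal$, with $m\geq2$, and suppose $s=c(\Jcal)-\dim D_\Jcal\geq1$.

    Put $\Jcal^i=\langle F_i\rangle$, and let $T_i=\bigcup\Ical^i=F_i\cap\bigcup_{j\neq i}F_j$. Fix $i$ and let $\Jcal'=\bigcup_{j\neq i}\Jcal^j$. Induction for $\Jcal^i$ and $\Jcal'$ gives
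    $$\dim(D_{F_i}\cap D_{\Jcal'})=c(\Ical^i)+s.$$
    This intersection is contained in $D_{T_i}$, so it equals $D_{\cl(T_i)}\cap D_{\Jcal'}$. If $\cl(T_i)\neq F_i$, then induction for the smaller ideal $\langle\cl(T_i)\rangle\cup\Jcal'$ shows that it has dimension $c(\Ical^i)$, contrary to $s\geq1$. Therefore
    $$d(F_i)=d(\cl T_i)\leq d(T_i)\leq\varphi(\Ical^i)-ks.$$
    The ideals $\Jcal_{(3)},\Jcal_{(4)},\ldots$ are smaller than $\Jcal$, so $\varphi$ is non-negative on them. Using (\ref{eq:count}) and $d(F_i)\leq k\leq ks$, we obtain
    $$d\Big(\bigcup\Jcal\Big)\leq\varphi(\Jcal)+ks\leq ks+\sum_{i=1}^m\frac{d(F_i)-ks}{2}\leq\frac{d(F_1)+d(F_2)}{2}.$$
    This is impossible, since the flats $F_1$ and $F_2$ are properly contained in $\bigcup\Jcal$.
\end{proof}

The same count tolerates coefficients that vary with the flat. A {\em system of coefficients} on an ideal assigns a vector space $\Hfr(F)$ to each member $F$, together with compatible injections $\Hfr(F)\to\Hfr(F')$ for $F'\subset F$. Given elements $\theta_F\in D_F^\circ\otimes\Hfr(F)$, let $\theta_F(e)\in\Hfr(F)$ be the $e$-th coordinate of $\theta_F$, and put
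$$\partial\theta(e)=\sum_{F\ni e}\theta_F(e)\in\Hfr(\cl(e)).$$
This is understood to be zero if no member of the ideal contains $e$.

\begin{proposition} \label{prop:twisted}
    If $\partial\theta(e)=0$ for every $e$, then $\theta=0$.
\end{proposition}

\begin{proof}
    We prove the following by induction on $|\Jcal|$. {\em Suppose $\Jcal^0$ is an ideal with $\partial\theta(e)=0$ for all $e\notin\bigcup\Jcal^0$, and $\Jcal$ is the ideal generated by $\Jcal^0$ and the flats $F$ with $\theta_F\neq0$. Then $\varphi(\Jcal)\leq\varphi(\Jcal^0)$.} The proposition is the case $\Jcal^0=\emptyset$, because $\varphi$ is positive on non-empty ideals.

    Let $F_1,\ldots,F_m$ be the maximal members of $\Jcal$ not in $\Jcal^0$, and put $\Jcal^i=\langle F_i\rangle$. Then $\Jcal=\Jcal^0\cup\cdots\cup\Jcal^m$. By (\ref{eq:count}) and $d(F_i)\leq k$, it suffices to show that
    \begin{equation} \label{eq:shared}
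        \varphi(\Ical^i)\geq d(F_i)+k\qquad\text{for } i\geq1.
    \end{equation}
    Write $F=F_i$, and note that $\theta_F\neq0$ and $F\notin\Ical^i$. If $e\in F\setminus\bigcup\Ical^i$, then $e\notin\bigcup\Jcal^0$ and all members of $\Jcal$ containing $e$ lie in $\langle F\rangle$. So the restriction of $\theta$ to $\langle F\rangle$ has vanishing boundary outside $\bigcup\Ical^i$.

    Let $\bar\theta$ be the image of this restriction in the system of coefficients $\Hfr/\Hfr(F)$ on $\langle F\rangle$. Let $\Jcal'$ be generated by $\Ical^i$ and the flats where $\bar\theta$ is non-zero. As $\bar\theta_F=0$, we have $F\notin\Jcal'$, so induction gives $\varphi(\Jcal')\leq\varphi(\Ical^i)$.

    For $F'\in\langle F\rangle\setminus\Jcal'$ we have $\theta_{F'}\in D_{F'}^\circ\otimes\Hfr(F)$. The sum of these elements lies in $D_F\otimes\Hfr(F)$. Its coordinates vanish outside $T=\bigcup\Jcal'$, since the maps $\Hfr(F)\to\Hfr(\cl(e))$ are injective. Apply a functional on $\Hfr(F)$ that does not kill $\theta_F$. The result is a vector of $D_T$ that is not in $\sum_{F'\subsetneq F}D_{F'}$. Hence $\cl(T)=F$ and $\dim D_T\geq c(\Jcal')+1$. It follows that $d(F)\leq d(T)\leq\varphi(\Jcal')-k$, which gives (\ref{eq:shared}).
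\end{proof}

\subsection{The Two Critical Cases}

Let $D_Y^\circ$ be a complement of $D_\Pcal$ in $D$. By Proposition~\ref{prop:free},
\begin{equation} \label{eq:split}
    D=\bigoplus_{F\in\Pcal\cup\{Y\}}D_F^\circ\otimes P(F),
\end{equation}
compatibly with the subspaces indexed by $\Pcal$.

\begin{proposition} \label{prop:k+1}
    If $\rho\geq k$, then $H_p(K_{k+1}(\Ccal))=0$ for $p\geq2$.
\end{proposition}

\begin{proof}
    For $t=k+1$, the family $\Sigma_F$ is empty unless $F\in\Pcal$. By (\ref{eq:split}) and Proposition~\ref{prop:low}(2), the first two complexes in (\ref{eq:SES}) have homology only in degree zero. The claim follows from the long exact sequence.
\end{proof}

\begin{proposition} \label{prop:k+2}
    If $\rho=k+1$, then $H_p(K_{k+2}(\Ccal))=0$ for $p\geq2$.
\end{proposition}

\begin{proof}
    Here $\Pcal$ contains all non-trivial flats. For a non-empty flat $F_0$, write $C(F_0)=K_{k+2}(\Ccal;P(F_0))$. We can regard it as the complex of $k+1$ copies of $W$ in which $\Sigma_F$ consists of the sets of size at most $k+1-d(F)$ if $F\supset F_0$, and at most $k-d(F)$ otherwise. In particular $C(Y)=K_{k+1}(\Ccal)$, and $C(F_0)\subset C(F_1)$ for non-empty flats $F_1\subset F_0$.

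    {\bf Step 1}: The homology of $C(F_1)/C(F_0)$ is concentrated in degree one. To pass from $C(F_0)$ to $C(F_1)$, enlarge the families at the non-trivial flats $F$ with $F\supset F_1$ and $F\not\supset F_0$, in order of increasing rank. For $F$ of rank $q$, we add the sets of size $b=k+1-q$. By Lemma~\ref{lem:step}, each of them contributes
    $$\big(K_{q+1}(\Ccal|F;P(F_1))\otimes K_{b+1}(\Ccal/F;P(F_2))\big)[1],$$
    where $F_2=\cl(F\cup F_0)\setminus F$ is non-empty. The two configurations have ranks $q$ and $b$, and both ranks are at most $k$. So Proposition~\ref{prop:low}(2) applies to both factors.

    {\bf Step 2}: By Step 1, the spaces $\Hfr(F)=H_1(C(F))$ and the maps induced by inclusion form a system of coefficients, which extends to $F=Y$. By Step 1 with $F_0=Y$ and Proposition~\ref{prop:k+1}, we also have $H_p(C(F))=0$ for $p\geq2$. Now (\ref{eq:SES}) and (\ref{eq:split}) show that $H_p(K_{k+2}(\Ccal))=0$ for $p\geq3$, and that $H_2(K_{k+2}(\Ccal))$ is the kernel of
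    $$\partial:\bigoplus_{F\in\Pcal\cup\{Y\}}D_F^\circ\otimes\Hfr(F)\longrightarrow\bigoplus_{e\in Y}\Hfr(\cl(e)).$$

    {\bf Step 3}: Let $\theta$ be in this kernel. Proposition~\ref{prop:twisted}, applied to the system $\Hfr/\Hfr(Y)$ on $\Pcal$, shows that $\theta\in D\otimes\Hfr(Y)$. On this subspace $\partial$ is injective, because $D\to\KK^Y$ and the maps $\Hfr(Y)\to\Hfr(\cl(e))$ are. Hence $\theta=0$.
\end{proof}

\section{Higher Degree}

In this section we finish the proof of Theorem~\ref{thm:B} and deduce the results on base rings.

\subsection{The Vanishing Theorem} \label{sec:vanishing}

\begin{proposition} \label{prop:high}
    Let $k<t\leq\rho+1$ and $\mu=\min(t,\rho)$. Then $H_p(K_t(\Ccal))=0$ for $p>\max(1,\mu-k)$.
\end{proposition}

\begin{proof}
    If $\mu\leq k+1$, this is Proposition~\ref{prop:k+1} or~\ref{prop:k+2}. Assume $\mu\geq k+2$, and induct on $|Y|+t$ using Lemma~\ref{lem:filtration}. Since $t-1\leq\mu$, the subcomplex $K_{t-1}(\Ccal)\otimes W$ satisfies the required bound.

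    In a quotient (\ref{eq:piece}), we have $1\leq q\leq\mu-1$ and $b\leq\mu-q\leq\rho-q$. By induction and Proposition~\ref{prop:low}(1), the homology of $K_b(\Ccal/F)$ lies in degrees at most $\max(b-k,0)$. That of $K_{q+1}(\Ccal|F)$ lies in degrees at most $a$, where $a=0$ if $q<k$ and $a=\max(1,q-k)$ otherwise. Note that $a\leq\mu-k-1$, and that $a\leq q-1$ since $k\geq2$.

    If $b\leq k$, the quotient has homology in degrees at most $1+a\leq\mu-k$. If $b>k$, the bound is $1+a+b-k\leq q+b-k\leq\mu-k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
    By duality, take $\Fcal=\Zcal$. The cases $k\leq1$ and $t=0$ follow from Proposition~\ref{prop:retract}. Otherwise, combine Proposition~\ref{prop:dictionary} with Propositions~\ref{prop:low}(1) and~\ref{prop:high}.
\end{proof}

\subsection{Vanishing Implies the Koszul Property}

Write $R=R_M$. We may assume $0<r<n$, since otherwise $M$ has a single basis. Fix a finite affine cover of $X$. For a vector bundle $\Fcal$, let $\Gamma(\Fcal)$ be the direct sum over $k\geq0$ of the \v{C}ech complexes of $\Fcal\otimes\Lcal^k$, with the $k$-th summand in internal degree $k$. This is an exact functor to bounded complexes of graded $R$-modules. For such a complex $N$, let $\Tor_i(N)$ be the $i$-th homology of the derived tensor product of $N$ and $\KK$ over $R$.

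Call $\Fcal$ {\em positive} if it is a direct summand of a tensor power of $\Vcal$ or of a tensor power of $\Qcal$. By Corollary~\ref{cor:pure}, $\Gamma(\Fcal)$ is then quasi-isomorphic to the module $\bigoplus_{k\geq0}H^0(\Fcal\otimes\Lcal^k)$. Since the characteristic is zero, the bundles
$$\Lcal=\textstyle\bigwedge^r\Vcal,\qquad\Zcal\otimes\Lcal\cong\bigwedge^{n-r-1}\Qcal,\qquad\Scal\otimes\Lcal\cong\bigwedge^{r-1}\Vcal$$
are positive, and so are the tensor powers of each.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
    We show by induction on $i$ that, for every positive $\Fcal$, the space $\Tor_i(\Gamma(\Fcal))$ lives in degrees at most $i$. This is trivial for $i<0$. The irrelevant ideal of $R$ is quasi-isomorphic to $\Gamma(\Lcal)(-1)$. So the claim up to index $i-1$ implies that $\Tor_{i'}(\KK)$ lives in degrees at most $i'$ for all $i'\leq i$. As $\Tor_{i'}(\KK)$ always vanishes in degrees below $i'$, the claim for all $i$ gives the theorem.

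    For the induction step, it suffices to treat $\Fcal=\Vcal^{\otimes m}$. The argument for $\Qcal^{\otimes m}$ is identical, with $\Scal$ in place of $\Zcal$. By the resolution $(\Zcal\to\Ocal^E)^{\otimes m}$, it is enough to show that $\Tor_{i-j}(\Gamma(\Zcal^{\otimes j}))$ lives in degrees at most $i$ for each $j\geq0$. This is clear for $j=0$, as $\Gamma(\Ocal)$ is quasi-isomorphic to $R$.

    Let $j\geq1$. The part of $\Gamma(\Zcal^{\otimes j})$ in internal degrees at least $j$ is the subcomplex $\Gamma((\Zcal\otimes\Lcal)^{\otimes j})(-j)$. By induction, its $\Tor_{i-j}$ lives in degrees at most $(i-j)+j=i$.

    The quotient by this subcomplex is filtered by its homogeneous parts of degrees $k=0,\ldots,j-1$. Each part is a complex of trivial modules, so it is quasi-isomorphic to the sum of its cohomology groups $H^p(\Zcal^{\otimes j}\otimes\Lcal^k)$. Such a group contributes copies of $\Tor_{i-j+p}(\KK)(-k)$ to $\Tor_{i-j}$. If it is non-zero, then $p\leq j-k$ by Theorem~\ref{thm:B}. In particular $i-j+p\leq i$, so the contribution lives in degrees at most $i-j+p+k\leq i$.
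\end{proof}

\subsection{Polymatroids and Flag Varieties}

We use the standard passage from a polymatroid to a matroid by generic vectors.

\begin{proof}[Proof of Corollary~\ref{cor:poly}]
    Let the polymatroid be given by subspaces $V_1,\ldots,V_n$, and let $\Lambda\subset\ZZ^n$ be the semigroup generated by its bases. Fix a non-zero $u\in\Lambda$ that is a sum of $m$ bases. In multidegree $u$, the normalized bar complex of $\KK[\Lambda]$ has a basis consisting of the sequences of non-zero elements of $\Lambda$ with sum $u$. We must show that its homology is concentrated in degree $m$.

    Let $M$ be the matroid of a set $E$ consisting of $u_i$ generic vectors from each $V_i$. By Rado's theorem, a subset of $E$ is a basis of $M$ exactly when its vector of multiplicities is a basis of the polymatroid. Hence a subset is a disjoint union of bases exactly when this vector lies in $\Lambda$. In multidegree $1_E$, the bar complex of $R_M$ has a basis consisting of the ordered partitions of $E$ into non-empty subsets of this kind. Its coinvariants under $\prod_i\mathfrak S_{u_i}$ form the previous complex. Taking coinvariants is exact in characteristic zero, so Theorem~\ref{thm:A} applies.

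    A point of a flag variety gives representable matroids $M_1,\ldots,M_s$, and a very ample line bundle gives positive integers $a_1,\ldots,a_s$. The coordinate ring of the orbit closure is the toric ring whose generators are the sums of $a_i$ bases of $M_i$ over all $i$. By \cite{Edmonds}, it is the base ring of the polymatroid with rank function $\sum_ia_i\rk_{M_i}$. Taking direct sums of the representations shows that this polymatroid is representable.
\end{proof}

\section{Open Problems}

Question~\ref{q:HH} remains open for matroids that are not representable in characteristic zero. The flats and the counting in our proof make sense for any matroid, but the resolution of $\Lcal$ by linear dependencies does not. A combinatorial substitute for this resolution would be a natural route to the general case.

We used the characteristic in Theorems~\ref{thm:A} and~\ref{thm:B} only to split exterior powers off tensor powers. In small characteristic, divided powers of $\Zcal$ take the place of tensor powers and bring in Frobenius twists, which our bounds do not control. It would be interesting to know whether the Koszul property of a base ring can depend on the characteristic.

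Finally, Larson's counterexample is binary. For matroids representable in characteristic zero, White's conjecture on symmetric exchanges now depends only on pairs of bases. Is it true for these pairs?

\end{document}
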